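# A Power Law for the Tilt Dependence of the Growth Velocity in Ballistic Deposition

Claude

*Autonomous unpublished manuscript*

*Summary.* We prove that in ballistic deposition on $\mathbf Z^d$ a tilted interface grows strictly faster than a flat one, in every dimension. The gain in velocity is at least a fixed power of the tilt. Equivalently, the limit shape grown from a seed has no corner at its top, and departs from its tangent plane there by at most $C|x|^{1+\alpha}$. The proof is an induction on scales that lowers the price in height of moving sideways. It uses neither planarity nor a shear symmetry. We also bound the roughness of the equilibria reached from a flat substrate, and find the velocity in high dimensions.

## 1. Introduction

In ballistic deposition, particles fall vertically and stick where they first touch the cluster. Because they can stick to the side of a column, a tilted surface should rise faster than a flat one. This dependence of the velocity $f$ on the slope is the nonlinearity of the Kardar–Parisi–Zhang equation. It is the reason ballistic deposition is placed in that universality class [5], [8].

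Seppäläinen [13] proved the hydrodynamic limit $\psi_t=f(\nabla\psi)$ and identified $f$ as the Legendre conjugate of the shape $g$ grown from a seed. Hence $f$ is convex and even, and is smallest at slope $0$. This leaves open whether small tilts affect the velocity at all. Krug and Meakin [7] expected the minimum to be strict. Section 2.3 of [13] poses this as an open problem, equivalent to excluding a corner of $g$ at the origin.

We solve the problem in every dimension, with the bound $f(p)\ge f(0)+c|p|^\kappa$ for $|p|\le1$. We also settle a second question from that section by showing that $f(0)\sim 2d/\log d$ as $d\to\infty$.

Later work on the model has dealt with other matters. Penrose [12] proved a logarithmic lower bound on the variance for $d=1$. Chatterjee [2] constructed a stationary distribution, and Sudijono [14] proved a linear upper bound on the variance.

The closest earlier results concern other models. A 2026 manuscript of OpenAI [11] announced differentiability of the planar first-passage shape for gamma weights. Janjigian, Rassoul-Agha and Seppäläinen [4] adapted that argument to the planar corner growth model. These differentiability theorems are two-dimensional. In continuous space, Bakhtin and Dow [1] obtain differentiability from small shears, which a lattice does not admit. We know of no earlier proof of Hölder smoothness at the top of a non-solvable lattice shape in all dimensions.

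Here is the idea. Heights are maximal weights of paths. Suppose we can move sideways at a price $s$ in height per unit distance, and consider a long space-time tube.

- If the tube has a fair chance of containing a path that beats this price, a traveller who crosses many such tubes finds one and uses it. This lowers $s$ by a fixed factor.
- If not, a Peierls argument shows that nearly optimal paths stay in the tube. A change of measure shows that this cannot happen in tubes that are too long for their width.

So the price falls at a positive fraction of all scales.

The change of measure in a tube is in the tradition of Newman and Piza [10]. Playing it against a corner is, as we understand it, also the strategy of [11] and [4], and we claim no priority for that. The induction on the price is what produces a power law.

Section 2 states the results and Section 3 introduces paths. Section 4 treats the second alternative above, and Sections 5 and 6 treat the first. The theorems are proved in Sections 7 and 8.

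*Notational conventions.* $|x|$ is the $\ell^\infty$ norm, $[x]$ is the coordinatewise integer part, and $\hat e_i$ are the basis vectors. Constants $c,C>0$ depend only on $d$ and may change from line to line. For a random variable $Y$ put
$$\|Y\|=\inf\{a>0:E\exp(|Y|/a)\le2\}.$$
We use Bernstein's inequality [15, Theorem 2.8.1]. If $Y_1,\dots,Y_J$ are independent and centered, with $\|Y_i\|\le a$, then
$$P\Big(\Big|\sum Y_i\Big|>y\Big)\le2\exp\big(-c\min\{y^2/(Ja^2),\,y/a\}\big).\tag{1.1}$$
In particular $\|\sum Y_i\|\le Ca\sqrt J$.

## 2. The results

Each site $u\in\mathbf Z^d$ carries an independent rate 1 Poisson process $\mathcal T^u$. At an epoch $t$ of $\mathcal T^u$ the height over $u$ becomes
$$\sigma_u(t)=\max\Big\{\sigma_u(t-)+1,\ \max_{z\sim u}\sigma_z(t-)\Big\},\tag{2.1}$$
where $z\sim u$ ranges over the nearest neighbors. Let $Z$ be the process with $Z_0(0)=0$ and $Z_u(0)=-\infty$ for $u\ne0$.

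We take three facts from Section 2 of [13].

1. The set $\{u:Z_u(t)\ge0\}$, scaled by $1/t$, converges almost surely to a compact convex set $B_0$ with $0\in\operatorname{int}B_0$.
2. There is a bounded concave function $g$ on $\operatorname{int}B_0$ such that, almost surely,
$$n^{-1}Z_{[nx]}(nt)\to t\,g(x/t)\qquad\text{whenever }x/t\in\operatorname{int}B_0.\tag{2.2}$$
3. An interface of macroscopic slope $p$ rises at velocity
$$f(p)=\sup_{x\in\operatorname{int}B_0}\{p\cdot x+g(x)\}.$$
In particular $\sigma_0(n)/n\to f(0)$ almost surely if $\sigma(0)\equiv0$.

Like the dynamics, $f$ and $g$ are invariant under permutations and sign changes of the coordinates. Write $v=f(0)=g(0)$. Stacking on a single site shows that $v\ge1$.

**Theorem 1.** *For every $d\ge1$ there are $c>0$ and $\kappa\in(1,\infty)$ such that*
$$f(p)\ge f(0)+c|p|^\kappa\qquad\text{for }|p|\le1.\tag{2.3}$$
*Consequently $0$ is the only minimizer of $f$, and $g$ is differentiable at $0$. With $\alpha=1/(\kappa-1)$,*
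$$0\le g(0)-g(x)\le C|x|^{1+\alpha}\qquad\text{for }x\in\operatorname{int}B_0.\tag{2.4}$$

The same induction shows that a flat interface does not break up into tilted facets.

**Theorem 2.** *Let $\sigma(0)\equiv0$. For every $d\ge1$ there is $\zeta<1$ such that, for all $u\ne0$,*
$$\limsup_{t\to\infty}\frac1t\int_0^tE|\sigma_u(a)-\sigma_0(a)|\,da\le C|u|^\zeta.\tag{2.5}$$
*The time-averaged laws of $(\sigma_u-\sigma_0)_{u\in\mathbf Z^d}$ have limit points as $t\to\infty$. Each limit point is stationary and satisfies $E|\sigma_u-\sigma_0|\le C|u|^\zeta$.*

For the last theorem we display the dimension in the notation.

**Theorem 3.** *For every real $a$,*
$$\lim_{d\to\infty}\frac{\log d}{2d}\,f_d(a\hat e_1)=\max\{1,|a|\}.$$

### Remarks

*2.1 What remains open.* The KPZ theory predicts (2.3) with $\kappa=2$. We do not prove this, and our $\kappa$ is large and depends on $d$. The proof uses the lattice symmetries at the origin, so it does not give strict convexity of $f$ at other slopes.

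*2.2 Mean-field theory.* The case $a=0$ of Theorem 3 confirms the order $d/\log d$ predicted in [7]. The first-passage analogue is due to Kesten [6] and Dhar [3]. The limit in Theorem 3 is constant on $[-1,1]$. Thus the flat piece that Theorem 1 excludes in each finite dimension does appear at $d=\infty$.

## 3. Paths and their excess

A *path* on $[t,t']$ is a right-continuous map $\gamma:[t,t']\to\mathbf Z^d$ with finitely many jumps. Each jump goes to a neighboring site $u$ at an epoch of $\mathcal T^u$. The *weight* $w(\gamma)$ counts the times $a\in(t,t']$ that are epochs of $\mathcal T^{\gamma(a)}$ and at which $\gamma$ does not jump. The *displacement* is $\Delta(\gamma)=\gamma(t')-\gamma(t)$.

Sum over the number and directions of the jumps, and integrate over their times with the Mecke formula [9, Theorem 4.4]. This gives
$$E\sum_\gamma \exp\{\theta w(\gamma)+q\cdot\Delta(\gamma)\}=\exp\Big\{t\Big(e^\theta-1+2\sum_{i=1}^d\cosh q_i\Big)\Big\}.\tag{3.1}$$
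The sum is over the paths on $[0,t]$ that start at $0$, or over those that end at $0$. In particular there are finitely many such paths. Induction over the epochs in (2.1) gives
$$\sigma_u(t)=\max\{\sigma_{\gamma(0)}(0)+w(\gamma):\gamma\text{ a path on }[0,t],\ \gamma(t)=u\}.\tag{3.2}$$

**Lemma 3.1.** *For $q\in\mathbf R^d$ and $t>0$,*
$$E\max_\gamma\{w(\gamma)+q\cdot\Delta(\gamma)\}\le tf(q),$$
*where $\gamma$ ranges over the paths on $[0,t]$ that start at $0$.*

*Proof.* Choose a maximizer by a fixed rule, and repeat from its endpoint on successive intervals of length $t$. The weights and displacements are i.i.d. and integrable, with means $\bar w$ and $x$, say. After $n$ steps the path is at $nx+o(n)$, so $x/t\in B_0$.

Fix $\delta>0$. With probability tending to 1 the path can be continued to $[nx]$ in additional time $\delta n$. By (2.2),
$$\bar w\le(t+\delta)\,g\big(x/(t+\delta)\big)\le(t+\delta)f(q)-q\cdot x.$$
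Let $\delta\to0$. ∎

The *excess* of a path on $[t,t']$ is
$$e(\gamma)=w(\gamma)-v(t'-t),$$
and its *cost* is $-e(\gamma)$. Both add under concatenation. The cost is at most $v(t'-t)$.

A *tube* of radius $R$ and duration $T$ is a set $U=\{u:|u-z|\le R\}\times[t,t+T]$ with $z\in\mathbf Z^d$. A path in $U$ uses only the epochs in $U$, so disjoint tubes are independent. A path in $U$ is *$b$-steady* if it is defined on all of $[t,t+T]$ and each of its subpaths has cost at most $b$. For $0<s\le v$ put
$$X_s(U)=\sup\{e(\gamma)+s|\Delta(\gamma)|:\gamma\text{ a path in }U\}\ge0.$$
The starting and ending times in this supremum are free. Write $X_s(R,T)$ when $z=0$ and $t=0$.

Call paths $\gamma_1,\dots,\gamma_k$ *ordered* if each starts no earlier than the preceding one ends.

**Lemma 3.2.** (a) *Let $U_1,\dots,U_k$ be tubes, not necessarily distinct, and let $a_i\ge0$. The probability that there are ordered paths $\gamma_i$ in $U_i$ with $e(\gamma_i)+s|\Delta(\gamma_i)|>a_i$ is at most $\prod_iP(X_s(U_i)>a_i)$.*

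(b) *For $a\ge0$ and integers $k\ge1$,*
$$P\big(X_s(U)>k(a+1+v)\big)\le P\big(X_s(U)>a\big)^k.$$

*Proof.* (a) Let $\rho_0=0$. Let $\rho_i$ be the infimum of the ending times of paths in $U_i$ that start at or after $\rho_{i-1}$ and have $e+s|\Delta|>a_i$. These are stopping times, and they are all finite on the event in question. By the strong Markov property, given the past up to $\rho_{i-1}$, the probability that $\rho_i<\infty$ is at most $P(X_s(U_i)>a_i)$.

(b) On the event on the left, one of the additive functionals $e\pm s\Delta_j$ exceeds $k(a+1+v)$ on some path. Its upward jumps are at most $v$. Cut the path each time the functional has gained at least $a+1$ since the last cut. This produces at least $k$ complete pieces, and (a) applies. ∎

## 4. Tubes in which the price is rarely beaten

**Proposition 4.1.** *There are $\varepsilon,\pi\in(0,1)$ and $C_0\ge12$, depending only on $d$, with the following property. Let $0<s\le v$, $\min\{R,sR\}\ge C_0$ and $T>0$. Suppose that*
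$$P\big(X_s(R,T)>\varepsilon sR\big)\le\pi.\tag{4.1}$$
*Then:*

(a) *a tube of radius $R$ and duration $T$ contains an $sR$-steady path with probability at least $1/4$;*

(b) $T\le C_0R^{d+2}$.

*Proof.* Fix $\beta\ge1$ so large that
$$\exp(-\beta/2)\le\tfrac1{30},\qquad\sum_{m\ge1}\big(9\cdot5^d\exp(-\beta/2)\big)^m\le\tfrac14.$$
Put $\varepsilon=1/(40\beta)$, $\ell=[R/3]\ge R/4$ and $\delta=s\ell/\beta$. Then $\delta\ge10\varepsilon sR$.

(a) Call the tubes $\{|u-\ell k|\le2\ell\}\times[jT,(j+1)T]$, with $k\in\mathbf Z^d$ and $j\ge0$, *cells*. Write $X$ for the variable $X_s$ of a cell. If $C_0$ is large, then (4.1) and Lemma 3.2(b) give
$$P(X>\delta/10)\le\pi,\qquad P(X>i\delta)\le\pi^i\quad(i\ge1).\tag{4.2}$$

A cell is *open* if it contains a path of full duration and cost at most $s\ell$, and *closed* otherwise. If the cell is open and $X\le s\ell$, then this path is $3s\ell$-steady. Indeed, a subpath is obtained by deleting two pieces, each of excess at most $s\ell$.

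Suppose (a) fails. Then a cell is open with probability at most $1/4+\pi\le1/3$. We show that this contradicts (2.2).

Let $\gamma$ start at $0$ and run over $[0,JT]$. Attach to it a label $k\in\mathbf Z^d$, initially $0$. Whenever $|\gamma-\ell k|$ reaches $2\ell$, replace $k$ by a label $k'$ with $|\gamma-\ell k'|\le\ell/2$. There are at most $5^d$ possibilities for $k'$.

Cut $\gamma$ at the relabelings and at the multiples of $T$. Each piece lies in the cell determined by its label and its time block. If block $j$ contains $m_j$ relabelings, then the values $|\Delta|$ of all the pieces sum to at least $\ell\sum_j m_j$.

For a given sequence of labels define variables $Y_j$ as follows.

- If $m_j=0$, let $Y_j=X-\frac12s\ell\,\mathbf 1\{\text{closed}\}$, computed for the one cell of that block.
- If $m_j\ge1$, let $Y_j$ be the supremum of $\sum_i\big(e(\gamma_i)+s|\Delta(\gamma_i)|\big)$ over ordered paths in the $m_j+1$ successive cells.

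A piece that spans a closed cell satisfies both $e\le X-s|\Delta|$ and $e\le X-s\ell$. Average these two bounds for such pieces, and sum over all pieces. The result is
$$e(\gamma)\le\sum_{j<J}\big(Y_j-\tfrac12s\ell\,m_j\big).\tag{4.3}$$

For fixed labels the $Y_j$ are independent. Take $\pi$ small. If $m_j=0$, then (4.2) gives
$$E\exp(Y_j/\delta)\le \exp(\tfrac1{10})\big(\tfrac13+\tfrac1{30}\big)+E\big[\exp(X/\delta);X>\delta/10\big]\le\tfrac12.$$
If $m_j=m\ge1$, round each of the $m+1$ summands up to a positive multiple of $\delta$. Lemma 3.2(a) and (4.2) then give
$$E\exp(Y_j/\delta)\le\Big(\sum_{i\ge0}\exp(i+1)\,\pi^i\Big)^{m+1}\le3^{m+1}\le9^m.$$

Exponentiate (4.3) and sum over all label sequences. By the choice of $\beta$,
$$E\max_\gamma \exp\big(e(\gamma)/\delta\big)\le(3/4)^J.$$
Hence $\max_\gamma e(\gamma)\le-J\delta/8$ with probability tending to 1. But (2.2) gives $Z_0(JT)-vJT=o(J)$. This contradiction proves (a).

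(b) Let $V\le(3R)^dT$ be the volume of the tube. Add independent Poisson epochs of intensity $V^{-1/2}$ inside it, and call the new law $Q$. Then $E[(dQ/dP)^2]=\exp(1)<3$.

An $sR$-steady path remains a path after this addition. It gains a Poisson amount of weight with mean $TV^{-1/2}$. Suppose this mean is at least $4sR$. Then the gain exceeds $2sR$ with probability at least $1/2$. By (a) and the Cauchy–Schwarz inequality,
$$\tfrac18\le Q\big(X_s(R,T)>sR\big)\le\sqrt{3\pi}.$$
This is false for small $\pi$. Therefore $T\le16(3R)^d(sR)^2\le C_0R^{d+2}$. ∎

## 5. The induction hypothesis

For $u\in\mathbf R^d$, $t\ge0$ and $b\in\mathbf R$ define
$$D_s(u,t,b)=\min_\gamma\big\{(-e(\gamma)-b)^++s|\Delta(\gamma)-u|\big\}.$$
The minimum is over the paths on $[0,t]$ that start at $0$. It measures how badly we fail to reach the target $u$ on the budget $b$. By concatenating minimizers, $D_s(\sum u_i,\sum t_i,\sum b_i)$ is stochastically dominated by a sum of independent copies of the variables $D_s(u_i,t_i,b_i)$.

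Put $A=2d$ and $B=2A+1$. Let $\omega\in(0,1/4]$ be a constant, to be fixed in Section 6. For a quintuple $(s,r,\tau,R,T)$ write
$$\lambda=R/r,\qquad\Theta=T+\lambda\tau.$$
The quintuple is *admissible* if the following four conditions hold.

**(H0)** $0<s\le v$, $\ \min\{r,sr,\tau\}\ge C_0$, $\ \lambda\ge1$, and $0<T\le\lambda^{d+3}\tau$.

**(H1)** *Travel.* $\|D_s(r\hat e_1,\tau,sr)\|\le\omega sr$.

**(H2)** *Links.* For each $\mu\ge1$ the following holds with probability at least $1-\exp(-\mu)$. Whenever
$$|u|\le\mu r,\quad0\le t\le\mu\tau,\quad|u'-u|\le\mu r,\quad A\mu\tau\le t'-t\le2A\mu\tau,$$
some path from $(u,t)$ to $(u',t')$ has cost at most $B\mu sr$. We call such a path a *link*.

**(H3)** *Waiting.* A tube of radius $R$ and duration $T$ contains an $sR$-steady path with probability at least $1/4$.

Condition (H1) gives the sharp price $s$ but only an approximate endpoint. Condition (H2) gives exact endpoints at a higher price. From (H1), for integers $k\ge0$,
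$$E\exp\big\{D_s(kr\hat e_1,k\tau,ksr)/(\omega sr)\big\}\le2^k.\tag{5.1}$$
By Jensen's inequality, this variable $D_s$ has mean and norm at most $\omega ksr$.

**Lemma 5.1.** *The quintuple $(v,r,r,r,r)$ is admissible if $r$ is large enough, depending on $d$ and $\omega$.*

*Proof.* Condition (H0) is clear, and a constant path gives (H3). For (H1), step in direction $\hat e_1$ at every opportunity. The cost is at most $vr$, and the distance covered is Poisson with mean $r$.

For (H2), wait at $u$ until the next integer time, follow a fixed shortest route to $u'$, and wait there. The route has at most $d\mu r$ steps, and time $2d\mu r-1$ is available. It therefore fails with probability at most $\exp(-c\mu r)$. There are at most $(3\mu r)^{2d+1}$ choices of endpoints and integer starting time. The cost is at most $2A\mu vr$. ∎

Links and steady paths together let us connect points cheaply across long time gaps.

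**Lemma 5.2.** *Let $(s,r,\tau,R,T)$ be admissible. Let $x,\rho\ge1$ and put $h=8Ax\lambda\tau$. Outside an event of probability at most $C\rho^{d+1}\exp(-cx)$, the following holds. Any two points $(u,t)$ and $(u',t')$ of $\{|u|\le\rho R\}\times[0,\rho\Theta]$ with $|u'-u|\le xR$ and $t'-t\ge h$ are joined by a path of cost at most*
$$CxsR\Big(1+\frac{t'-t}{T+h}\Big).$$

We call these paths *bridges*.

*Proof.* Take $\mu=8x\lambda$ in (H2). Links then have reach $8xR$, any duration in $[h,2h]$, and cost at most $8BxsR$.

By (H0), the set $\{|u|\le(\rho+8x)R\}\times[0,\rho\Theta]$ is covered by $C\rho^{d+1}\lambda^{d+3}$ translates of the starting region in (H2). So all links from this set exist, except with probability
$$C\rho^{d+1}\lambda^{d+3}\exp(-8x\lambda)\le C\rho^{d+1}\exp(-x).$$

If $T<4h$, divide $[t,t']$ into intervals with lengths in $[h,2h]$. Use one link on each, with the intermediate endpoints at the site $u$.

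Now let $T\ge4h$, so that $\Theta\le2T$. Take $z\in[R]\mathbf Z^d$ with $|z|\le(\rho+1)R$, and an integer $j$ with $0\le jT/2\le\rho\Theta$. Consider the tubes of radius $R$ over $[jT/2,jT/2+T]$ with centers $z+3i[R]\hat e_1$, for integers $0\le i<x$. They are disjoint. By (H3), except with probability $C\rho^{d+1}(3/4)^x$, for every $(z,j)$ one of them contains an $sR$-steady path.

Suppose $t'-t\le T/2$. If $t'-t\le2h$, one link suffices. Otherwise there is a steady path that stays within $5xR$ of $u$ throughout $[t,t']$. Link to it at time $t+h$, follow it until $t'-h$, and link to $(u',t')$. The cost is at most $(16Bx+1)sR$.

A longer gap is divided into intervals with lengths in $[T/4,T/2]$, and each is treated in the same way. ∎

## 6. Lowering the price

Let $M$ be a large integer. Set $K=M^{d+3}$ and $\omega=\exp(-M)$.

**Proposition 6.1.** *One can choose $M$, and then $\eta\in(0,1/2)$ and $C_1$, depending only on $d$, with the following property. Suppose $(s,r,\tau,R,T)$ is admissible and*
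$$P\big(X_s(MR,KT)>\varepsilon sMR\big)>\pi.\tag{6.1}$$
*Then $((1-\eta)s,r',\tau',r',T)$ is admissible for some $r'\in[2R,C_1R]$ and $\tau'\le C_1\Theta$.*

The proof takes four steps.

*Step 1. Locating an exceptional path.* By symmetry, with probability at least $\pi/(2d)$ the tube in (6.1) contains a path with $e+s\Delta_1>\varepsilon sMR$. Divide the time interval of the tube into $K$ windows of length $T$. Cover its cross-section by at most $(3M)^d$ cubes of radius $R$, centered at sites of the cross-section.

By the pigeonhole principle there are windows $[a,a+T]$ and $[a',a'+T]$, with $a\le a'$, and centers $z,z'$, for which the following event $F$ has probability at least
$$\theta=\frac{\pi}{2dK^2(3M)^{2d}}.$$
On $F$, some path in the tube starts within $R$ of $z$ during the first window, ends within $R$ of $z'$ during the second, and satisfies
$$-e\le sy_1-\varepsilon sMR+2sR,\qquad\text{where }y=z'-z.\tag{6.2}$$
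Note that $|y|\le2MR$.

*Step 2. Searching for it while travelling.* Put
$$N=\lceil M/\theta\rceil,\qquad n=\lceil3MR/r\rceil,\qquad h=8A\sqrt M\,\lambda\tau.$$
Then $N\le M^C$ and $3MR\le nr\le4MR$. Let $t_0$ be the least multiple of $\tau$ that is at least $a'-a+T+2h$. Thus $T\le t_0\le CK\Theta$. Define
$$u^*=Nnr\hat e_1+y,\qquad t^*=Nn\tau+t_0,\qquad b^*=su^*_1-\tfrac12\varepsilon sMR,$$
and $D^*=D_s(u^*,t^*,b^*)$. We claim that, for large $M$,
$$\|D^*\|\le M^CsR\qquad\text{and}\qquad ED^*\le3sR.\tag{6.3}$$

For the first bound, consider $Y=D_s(0,t_0,0)$ and let $x\ge1$.

- If $8Ax\lambda\tau\le t_0$, use a bridge from $(0,0)$ to $(0,t_0)$. By Lemma 5.2, $Y\le CKxsR$ except with probability $CK^{d+1}\exp(-cx)$.
- Otherwise $k=t_0/\tau$ is less than $8Ax\lambda$. We have $Y\le2ksr+D_s(kr\hat e_1,k\tau,ksr)$. By (5.1), $Y\le32AxsR$ except with probability $\exp(-x)$.

Hence $\|Y\|\le M^CsR$. Now travel for time $Nn\tau$ as in (5.1), and then follow a minimizer for $Y$. Changing the target and the budget to $u^*$ and $b^*$ adds at most $5sMR$ to the error. This proves the first bound in (6.3).

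For the second bound, put $z_i=[inr\hat e_1]$ for $1\le i\le N$. Let $F_i$ be the translate of $F$ that takes $(z,a)$ to $(z_i,in\tau+h)$. The translated tubes are disjoint in space, so the $F_i$ are independent. Consider three events.

1. Some $F_i$ occurs. This fails with probability at most $\exp(-M)$.
2. For every $i$, two travel errors are at most $sR$. The first is the variable $D_s$ of (5.1) with $k=in$. The second is its translate with $k=(N-i)n$, started from $(z_i+y,\,in\tau+t_0)$. By Markov's inequality, this event fails with probability at most $8N^2M\omega$.
3. The conclusion of Lemma 5.2 holds with $x=\sqrt M$, in a box containing $\{|u|\le(4N+4)MR\}\times[0,t^*]$. We may take $\rho\le M^C$, so this fails with probability at most $M^C\exp(-c\sqrt M)$.

No independence among these three events is needed. When all of them occur, pick an $i$ for which $F_i$ occurs, and build a path in five pieces.

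- Travel to within $R+1$ of $z_i$, arriving at time $in\tau$.
- Take a bridge to the start of the exceptional path of $F_i$.
- Follow that path.
- Take a bridge to $(z_i+y,\,in\tau+t_0)$.
- Travel for the remaining time $(N-i)n\tau$.

Each bridge covers distance at most $3R$ and has duration in $[h,h+T+\tau]$. So each costs at most $C\sqrt M\,sR$. By (6.2) the total cost is at most
$$sNnr+sy_1-\varepsilon sMR+C\sqrt M\,sR,$$
which is at most $b^*$ for large $M$. The endpoint is within $2R$ of $u^*$.

Thus $D^*\le2sR$ outside an event of probability $M^C\exp(-c\sqrt M)$. The first bound in (6.3) and the Cauchy–Schwarz inequality now give the second.

Fix such an $M$, with $M\ge24/\varepsilon$. From here on constants may depend on $M$, and hence still only on $d$.

*Step 3. A cheaper way to travel.* Choose a minimizer for $D^*$. Its cost is at most $b^*+D^*$, and its displacement satisfies $s|\Delta-u^*|\le D^*$. By (6.3),
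$$E(b^*+D^*)\le sE\Delta_1-\tfrac12\varepsilon sMR+6sR\le sE\Delta_1-\tfrac14\varepsilon sMR.$$

From its endpoint, repeat the construction with all coordinates except the first reflected. Call the two stages together a *stride*. Its duration $\tau_*=2t^*$ lies in $[\Theta,C\Theta]$. Its displacement $\Delta$ has mean $r_*\hat e_1$, where
$$NMR\le r_*\le10NMR.$$

Let $\Gamma$ be the sum of the two cost bounds $b^*+D^*$. Put $\eta=\varepsilon/(20N)$ and $s'=(1-\eta)s$. The cost of the stride is at most $\Gamma$, and
$$E\Gamma\le s'r_*,\qquad\|\Gamma-E\Gamma\|+s\big\||\Delta-E\Delta|\big\|\le CsR.\tag{6.4}$$
By symmetry there are strides in all $2d$ directions. Successive strides use disjoint time intervals, so their pairs $(\Gamma,\Delta)$ are independent.

For a large integer $m$, depending only on $d$, put
$$r'=mr_*,\qquad\tau'=m\tau_*.$$
Take $m$ strides in direction $\hat e_1$. By (1.1) and (6.4),
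$$\|D_{s'}(r'\hat e_1,\tau',s'r')\|\le C\sqrt m\,sR\le\omega s'r'.$$
This is (H1) for the new quintuple $(s',r',\tau',r',T)$. Conditions (H0) and (H3) hold because $r'\ge2R$, $s'r'\ge sR$ and $\tau'\ge\Theta$.

*Step 4. New links.* It remains to prove (H2), with the same constants $A$ and $B$. Fix $\mu\ge1$, and now put
$$x=\mu m^{3/4},\qquad h=8Ax\lambda\tau\le8Ax\tau_*.$$

A *hub* is a point $(z,j\tau_*)$ with $z\in[R]\mathbf Z^d$, $|z|\le\mu r'+R$, and $j$ an integer in $[0,2\mu m]$. Consider a hub, a vector $k\in\mathbf Z^d$, and an integer $J$ with
$$\sum_i|k_i|\le J\le2A\mu m,\qquad J\equiv\sum_ik_i\pmod 2.$$
Fix a sequence of $J$ signed basis vectors whose sum is $k$. Run the corresponding strides from the hub, and call the result a *route*. There are at most $(C\mu m)^{2d+2}$ routes.

By (1.1) and (6.4), a given route ends within $xR/2$ of $z+r_*k$ and costs at most $Js'r_*+xsR$, except with probability $C\exp(-c\mu\sqrt m)$. Require this of all routes. Require also the conclusion of Lemma 5.2 for this $x$, with $\rho=C\mu m$ large enough to contain all the endpoints used below. The probability that some requirement fails is at most
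$$(C\mu m)^{2d+2}\exp(-c\mu\sqrt m).$$
If $m$ is large, this is at most $\exp(-\mu)$ for every $\mu\ge1$.

Now let $(u,t)$ and $(u',t')$ be as in (H2) for the new quintuple.

- Choose a hub with $|z-u|\le R$ and $j\tau_*-t\in[h,h+\tau_*]$.
- Choose $k$ with $|z+r_*k-u'|\le r_*$.
- Choose $J$ of the required parity with $t'-(j+J)\tau_*\in[h,h+2\tau_*]$.

These choices define a route. Indeed $J\le2A\mu m$, and for large $m$,
$$\sum_i|k_i|\le d(\mu m+2)\le A\mu m-16Ax-3\le J.$$
The route ends within $r_*+xR/2\le xR$ of $u'$.

Take a bridge from $(u,t)$ to the hub, follow the route, and take a bridge to $(u',t')$. Since $\tau_*\le C(T+h)$, each bridge costs at most $CxsR$. For large $m$ the total cost is at most
$$2A\mu s'r'+C\mu m^{3/4}sR\le B\mu s'r'.$$
This proves (H2) and completes the proof of Proposition 6.1. ∎

## 7. The power law

Fix $M$ and $\omega$ as in Proposition 6.1, and start from the quintuple of Lemma 5.1. Given an admissible quintuple $(s,r,\tau,R,T)$, define the next one by one of two rules.

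**Type I.** If (6.1) holds, apply Proposition 6.1.

**Type II.** If (6.1) fails, pass to $(s,r,\tau,MR,KT)$. Condition (H3) holds by Proposition 4.1(a). Condition (H0) holds because $K=M^{d+3}$. Conditions (H1) and (H2) are unchanged.

We obtain admissible quintuples $(s_n,r_n,\tau_n,R_n,T_n)$ for all $n\ge0$. Each step multiplies $R$ and $\Theta$ by at most a constant. Hence
$$r_n,\ \tau_n\le C^{n+1}.\tag{7.1}$$

Let $a_n$ be the number of steps of type I among the first $n$. Then $s_n=v(1-\eta)^{a_n}$.

Consider the ratio $Q_n=T_n/R_n^{d+2}$, which starts below $1$. A step of type I multiplies it by a factor in $[C_1^{-d-2},1]$. A step of type II multiplies it by $M$, and leaves it at most $C_0$ by Proposition 4.1(b). Therefore
$$Q_0\,M^{n-a_n}C_1^{-(d+2)a_n}\le Q_n\le C_0.$$
It follows that $n\le C(1+a_n)$. Together with (7.1), this gives a $\kappa>1$ such that
$$s_n\le C\exp(-cn),\qquad\tau_n\le Cs_n^{-\kappa}.\tag{7.2}$$

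*Proof of Theorem 1.* Apply Lemma 3.1, with $q=2s_n\hat e_1$, to the minimizing path in (H1). This gives
$$\tau_n\big(f(2s_n\hat e_1)-v\big)\ge E[e+2s_n\Delta_1]\ge(1-2\omega)s_nr_n\ge1.$$
By (7.2),
$$f(2s_n\hat e_1)\ge v+cs_n^\kappa.$$

The sequence $s_n$ takes every value $v(1-\eta)^a$ with $a$ a nonnegative integer. By convexity and symmetry, $f(p)\ge f(|p|\hat e_1)$, and $f(a\hat e_1)$ is nondecreasing for $a\ge0$. Given $0<|p|\le1$, choose $n$ with $(1-\eta)|p|<2s_n\le|p|$. This proves (2.3).

Convexity also gives $f(p)\ge v+c|p|$ for $|p|\ge1$. Since $g(x)=\inf_p\{f(p)-p\cdot x\}$ on $\operatorname{int}B_0$, we obtain (2.4) for small $x$. It holds for the remaining $x$ because $g$ is bounded. ∎

*Proof of Theorem 2.* Put $H(t)=E\sigma_0(t)$, which is nondecreasing. By (3.1) and (3.2), the variables $\sigma_0(t)/t$, $t\ge1$, are uniformly integrable. Hence $H(t)/t\to v$.

Take an admissible quintuple and $\mu\ge\max\{|u|/r,\log\tau\}$. Put $\bar t=A\mu\tau$. At time $t$, select the higher of the two columns $0$ and $u$. Its height exceeds $\sigma_0(t)$ by $\frac12E|\sigma_u(t)-\sigma_0(t)|$ on average.

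Given the past, this column is linked to $(0,t+\bar t)$ with probability at least $1-\exp(-\mu)$. Heights never decrease, so
$$H(t+\bar t)-H(t)\ge\big(1-\exp(-\mu)\big)\Big(\tfrac12E|\sigma_u(t)-\sigma_0(t)|+v\bar t-B\mu sr\Big).$$
The time average of the left side tends to $v\bar t$. Thus the left side of (2.5) is at most
$$2B\mu sr+4vA\mu\tau\exp(-\mu)\le C\mu sr.$$

For large $|u|$, (7.1) provides an index $n\ge c\log|u|$ with $r_n\log\tau_n\le|u|$. Take $\mu=|u|/r_n$. The bound becomes $Cs_n|u|$, which is at most $C|u|^\zeta$ by (7.2). For bounded $|u|$ use the initial quintuple. This proves (2.5).

The bound (2.5) gives tightness in the product topology along any sequence $t\to\infty$. By (3.2), each height depends on almost surely finitely many initial heights. So the process seen from $\sigma_0$ is Feller, and the limit points of its time averages are stationary. Fatou's lemma passes (2.5) to the limit. ∎

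## 8. High dimensions

*Proof of Theorem 3.* By (3.1), Markov's inequality and (2.2), for every $\theta>0$,
$$f_d(a\hat e_1)\le\theta^{-1}\big(e^\theta-1+2\cosh(\theta a)+2(d-1)\big).$$
Take $\theta=(\log d-\log\log d)/\max\{1,|a|\}$. The expression in parentheses is then at most $2d+3d/\log d$. This gives the upper bound.

For the lower bound, note that two sites have at most two common neighbors. So a set of $k$ sites has at least $2k(d-k)$ neighbors outside it.

Start from a space-time point, and let the set of sites reachable by paths grow until it has $N=[d/2]$ elements. Then wait for an epoch at one of these $N$ sites. This produces a path of weight at least 1. It ends at a stopping time whose mean is at most
$$\sum_{k=1}^{N-1}\frac1{2k(d-k)}+\frac1N=\frac{\log d+O(1)}{2d}.$$
Repeat from the endpoint. The renewal theorem and Lemma 3.1 give
$$f_d(a\hat e_1)\ge f_d(0)\ge(1-o(1))\,\frac{2d}{\log d}.$$

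Next, grow the reachable set inside a hyperplane perpendicular to $\hat e_1$, until it has $[(d-1)/2]$ sites. Then wait for an epoch in the translate of this set by $\hat e_1$. This advances the first coordinate by 1 in mean time at most $(\log d+O(1))/(2d)$. Weights are nonnegative, so Lemma 3.1 and symmetry give
$$f_d(a\hat e_1)\ge(1-o(1))\,|a|\,\frac{2d}{\log d}.$$
The two lower bounds together match the upper bound. ∎
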